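# Hölder and log-Hölder continuity of Lyapunov exponents of random cocycles without irreducibility

Claude

*Autonomous unpublished manuscript*

**Abstract.** Duarte and Graxinha proved that the top Lyapunov exponent of an i.i.d. cocycle in $\mathrm{Mat}_m(\mathbb R)$ is locally Hölder for the Wasserstein distance, assuming exponential moments, quasi-irreducibility and a spectral gap. We remove the last two assumptions on spaces of measures defined by moment inequalities alone. On these spaces the exponent is uniformly log-Hölder, and it is locally Hölder wherever it is simple. This covers all finitely supported invertible cocycles, in every dimension. In the space used by Duarte and Graxinha, we replace their two assumptions by a single weaker one, which gives a local log-Hölder modulus and is necessary for continuity on a neighborhood. The last section treats Schrödinger cocycles on strips and Gaussian cocycles of low rank.

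## 1. Introduction

A probability measure $\nu$ on $\mathrm{Mat}_m(\mathbb R)$ generates a *random linear cocycle*, whose iterates are the products $A^n=g_n\cdots g_1$ of independent matrices with law $\nu$. If $\log^+\|g\|$ is integrable, the *top Lyapunov exponent* is
$$L_1(\nu):=\lim_{n\to\infty}\frac{a_n(\nu)}n=\inf_{n\ge1}\frac{a_n(\nu)}n,\qquad a_n(\nu):=\mathbb E\log\|A^n\|.$$
The other exponents $L_2\ge\dots\ge L_m$ are determined by $L_1(\nu)+\dots+L_j(\nu)=L_1(\wedge^j\nu)$, where $\wedge^j\nu$ is the law of $\wedge^jg$.

Furstenberg and Kifer [FK] proved continuity of $L_1$ under irreducibility conditions, and Kifer [Ki] showed that it can fail when the weight of an atom tends to zero. For compactly supported measures on $\mathrm{GL}_m(\mathbb R)$, continuity holds if the supports are also required to converge. This is due to Bocker-Neto and Viana [BV] for $m=2$, and to Avila, Eskin and Viana [AEV] in general.

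Quantitative results are of two kinds. *Uniform* estimates compare any two measures in a neighborhood. Le Page [LP] obtained a Hölder estimate for strongly irreducible cocycles with a gap $L_1>L_2$. Duarte and Graxinha [DG] extended it to quasi-irreducible cocycles that may be non-invertible and non-compact. Barrientos and Malicet [BM1] treated invertible cocycles that are, up to transposition, quasi-irreducible, or compactly supported and almost-irreducible (see the account in [Ba]). Without irreducibility, Duarte and Klein [DK2] proved a weak-Hölder estimate for finitely supported $\mathrm{GL}_2(\mathbb R)$ cocycles with a gap. Duarte, Klein and Santos [DKS] showed that even this fails without a gap.

*Pointwise* estimates compare a perturbation with one fixed compactly supported measure. For $m=2$, Tall and Viana [TV] proved a Hölder estimate under a gap and a log-Hölder estimate in general. Barrientos [Ba] extended the first to all dimensions, building on [AEV]; see also [BSTV]. Liu and Viana [LV] obtained a log-Hölder estimate at semisimple measures whose exponents are all equal.

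Our main result, Theorem 2.1, gives uniform estimates in every dimension with no irreducibility assumption: log-Hölder in general, and Hölder under a gap. It also contains the main theorem of [DG] and extends it beyond the gap condition. For finitely supported measures, it improves the weak-Hölder modulus of [DK2] to a Hölder one and removes the restriction $m=2$. It also gives a quantitative form of [AEV] for such measures, with an independent proof. To our knowledge, these uniform estimates are new even for $m=2$. Combined with [Ba], the theorem yields pointwise log-Hölder continuity at every compactly supported measure on $\mathrm{GL}_m(\mathbb R)$. We do not determine the optimal exponents in these moduli.

The proof compares $L_1$ with the growth rate $\Lambda(t)$ of $(\mathbb E\|A^n\|^t)^{1/t}$ for small $t$. We measure vectors by an eigenfunction of the transfer operator, of the kind used by Guivarc'h and Le Page [GL]. This turns the length of $A^nv$ into a positive martingale. The change of coordinates may be very large, but we show that the cocycle keeps bounded moments after it. A second moment argument and a choice of an extremal $t$ then give $\Lambda(t)-L_1\le Ht^{\gamma_0}$, uniformly in the measure.

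Several other ingredients have known sources. Lemma 3.4 uses a version of the norm of Rota and Strang [RS]. Lemma 3.3 is a pathwise relative of Bochi's inequalities [Bo] and of the uniform product bound of Colbrook and Stepaniants [CS] for the joint spectral radius, whose proof also puts an almost extremal norm in diagonal form. The passage from large deviations to Hölder continuity is the avalanche principle method of Goldstein and Schlag [GS]; see also [DK1].

The results are stated in Section 2, and Section 3 collects inequalities for matrix products. Section 4 constructs the adapted coordinates. Section 5 contains the martingale argument. Large deviations are proved in Section 6 and the continuity statements in Section 7. Section 8 gives examples.

## 2. Statement of results

Fix $0<p\le1$ and $C\ge1$. Following [DG], put
$$\bar\Theta_p(\nu):=\int\|g\|^p\,d\nu(g),\qquad \underline\Theta_p(\nu):=\sup_{\|v\|=1}\int\|gv\|^{-p}\,d\nu(g).$$
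Let $\mathcal M^p_C$ be the set of probability measures on $\mathrm{Mat}_m(\mathbb R)$ for which both quantities are at most $C$. It carries the Wasserstein distance
$$W_p(\nu,\nu'):=\inf\mathbb E\|g-g'\|^p,$$
where the infimum is over couplings of $\nu$ and $\nu'$.

A subspace $E$ is *invariant* if $gE\subset E$ for $\nu$-a.e. $g$. We then write $\nu|_E$ and $\nu/E$ for the laws of the induced maps on $E$ and $\mathbb R^m/E$. The measure is *quasi-irreducible* if $L_1(\nu|_E)=L_1(\nu)$ for every invariant $E\neq\{0\}$. A *matrix coefficient* is a function $f(g)=\langle w,gv\rangle$ with $v,w\in\mathbb R^m$.

**Definition 2.1.** The space $\mathcal B^p_C$ of *balanced* measures consists of those $\nu\in\mathcal M^p_C$ that satisfy at least one of the following conditions.

**(B1)** The measure $\nu$ is carried by $\mathrm{GL}_m(\mathbb R)$, $\int\|g^{-1}\|^pd\nu\le C$, and every matrix coefficient satisfies
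$$\int|f|^p\,d\nu\le C\Big(\int|f|^{p/2}\,d\nu\Big)^2.\tag{2.1}$$

**(B2)** Every matrix coefficient that is not $\nu$-a.e. zero satisfies $\int|f|^pd\nu\cdot\int|f|^{-p}d\nu\le C$.

**Remark 2.1.** On a finite-dimensional subspace of $L^p$, the quasi-norms of $L^p$ and $L^{p/2}$ are comparable, by compactness. Hence *every* measure on $\mathrm{GL}_m(\mathbb R)$ with $\int\|g^{\pm1}\|^pd\nu<\infty$ lies in $\mathcal B^p_C$ for some $C$. Condition (B2) allows singular matrices, and it implies (2.1) by Jensen's inequality.

**Definition 2.2.** A measure $\mu\in\mathcal M^p_C$ has *slow quotients* if $L_1(\mu/E)<L_1(\mu)$ for every invariant subspace $E\ne\{0\},\mathbb R^m$.

**Remark 2.2.** Every irreducible measure has slow quotients, with or without a gap. So does every quasi-irreducible measure with $L_1>L_2$. Indeed, $\|\wedge^2A^n\|$ is at least the product of the norms of $A^n$ on $E$ and on $\mathbb R^m/E$, so
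$$L_1(\mu|_E)+L_1(\mu/E)\le L_1(\mu)+L_2(\mu).$$

We call a function $\varphi$ on a metric space *log-Hölder* if there are $K,\gamma>0$ such that
$$|\varphi(x)-\varphi(y)|\le K\Big(\log\frac1{\operatorname{dist}(x,y)}\Big)^{-\gamma}\quad\text{whenever }0<\operatorname{dist}(x,y)\le\tfrac12.$$

**Theorem 2.1.** *Let $\mathcal F$ be either*

1. *the whole space $\mathcal B^p_C$, or*
2. *a sufficiently small neighborhood in $\mathcal M^p_C$ of a measure with slow quotients.*

*Then the following hold for the distance $W_p$.*

*(a) The function $L_1$ is log-Hölder on $\mathcal F$. Moreover, there are $K,\gamma>0$ such that*
$$0\le\frac{a_n(\nu)}n-L_1(\nu)\le Kn^{-\gamma}\qquad(\nu\in\mathcal F,\ n\ge1).\tag{2.2}$$

*(b) Every $\mu\in\mathcal F$ with $L_1(\mu)>L_2(\mu)$ has a neighborhood $\mathcal V$ in $\mathcal F$ such that, for some $K,\alpha>0$,*
$$|L_1(\nu)-L_1(\nu')|\le K\,W_p(\nu,\nu')^\alpha\qquad(\nu,\nu'\in\mathcal V).$$

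By Remark 2.2, part (b) in case 2 contains [DG, Theorem 2.1].

**Remark 2.3.** Inequality (2.1) cannot be dropped from (B1). In Kifer's example [Ki], the matrix $\operatorname{diag}(2,\frac12)$ has weight $1-\delta$ and the rotation by $\pi/2$ has weight $\delta$. The exponent is $\log2$ for $\delta=0$ and vanishes for $\delta>0$. The gap cannot be dropped from (b), by [DKS].

The hypothesis in case 2 is sharp in the following sense.

**Proposition 2.2.** *Let $p<1$ and $C'>C$. If $\mu\in\mathcal M^p_C$ does not have slow quotients, then $\mu$ is a limit of discontinuity points of $L_1:\mathcal M^p_{C'}\to\mathbb R$.*

For invertible cocycles, exterior powers give the whole spectrum.

**Corollary 2.3.** *Regard the exponents of $\sum_{i=1}^kw_i\delta_{g_i}$ as functions of $(g_1,\dots,g_k)\in\mathrm{GL}_m(\mathbb R)^k$ and of the positive probability vector $(w_1,\dots,w_k)$. Each $L_j$ is log-Hölder on every compact set. The sum $L_1+\dots+L_j$ is locally Hölder on the open set $\{L_j>L_{j+1}\}$.*

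For compactly supported measures on $\mathrm{GL}_m(\mathbb R)$, let $\delta_{\mathcal T}$ be the $1$-Wasserstein distance plus the Hausdorff distance between the supports. Both are taken for the metric $\|g-h\|+\|g^{-1}-h^{-1}\|$.

**Corollary 2.4.** *For every compactly supported $\mu$ on $\mathrm{GL}_m(\mathbb R)$ there are $K,\gamma>0$ such that*
$$|L_j(\nu)-L_j(\mu)|\le K\Big(\log\frac1{\delta_{\mathcal T}(\nu,\mu)}\Big)^{-\gamma}\qquad(1\le j\le m)$$
*for all compactly supported $\nu$ with $\delta_{\mathcal T}(\nu,\mu)$ small enough.*

This corollary is the only result below that depends on the preprint [Ba].

We also obtain large deviation bounds that are stable under perturbation. For a single invertible law with a gap, bounds of this type were proved in [BM2].

**Theorem 2.5.** *In the setting of Theorem 2.1(b), the neighborhood $\mathcal V$ can be chosen so that for every $\varepsilon>0$ there are $K,c>0$ with*
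$$\mathbb P_\nu\Big(\Big|\frac1n\log\|A^n\|-L_1(\nu)\Big|>\varepsilon\Big)\le Ke^{-cn}\qquad(\nu\in\mathcal V,\ n\ge1).$$

## 3. Some inequalities

Write $\nu^n$ for the law of $A^n$. By independence, $\bar\Theta_t(\nu^n)$ and $\underline\Theta_t(\nu^n)$ are submultiplicative in $n$. If $\bar\Theta_p(\nu)<\infty$ and $0<t\le p$, define the *moment exponent*
$$\Lambda_\nu(t):=\lim_{n\to\infty}\frac1{nt}\log\mathbb E\|A^n\|^t=\inf_{n\ge1}\frac1{nt}\log\mathbb E\|A^n\|^t.$$
It is nondecreasing in $t$. Exchanging the infima over $t$ and $n$ shows that $\Lambda_\nu(t)\to L_1(\nu)$ as $t\to0$.

Put $\ell:=p^{-1}\log C$. For $\nu\in\mathcal M^p_C$, Jensen's inequality gives
$$-\ell\le L_1(\nu)\le\Lambda_\nu(t)\le\ell.\tag{3.1}$$
In this case $\Lambda_\nu$ is continuous on $(0,p)$, since $t\Lambda_\nu(t)$ is finite and convex.

**Lemma 3.1.** *Let $\nu,\nu'\in\mathcal M^p_C$.*

1. *If $E$ is invariant for $\nu$, then $L_1(\nu)=\max\{L_1(\nu|_E),L_1(\nu/E)\}$.*
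2. *We have $|a_n(\nu)-a_n(\nu')|\le\frac2p(2C)^nW_p(\nu,\nu')^{1/2}$. In particular, $L_1$ is upper semicontinuous on $\mathcal M^p_C$.*

*Proof.* (1) The off-diagonal block of $A^n$ is a sum of $n$ terms. Each has three independent factors: a product on $E$, a block of one $g_i$, and a product on $\mathbb R^m/E$. Subadditivity of $x\mapsto x^t$ gives $\Lambda_\nu(t)=\max\{\Lambda_{\nu|_E}(t),\Lambda_{\nu/E}(t)\}$. Now let $t\to0$.

(2) Build $A^n$ and $A'^n$ from independent copies of a coupling. Telescoping gives
$$\mathbb E\|A^n-A'^n\|^p\le nC^{n-1}\,\mathbb E\|g-g'\|^p.$$
For $x,y>0$ we have $|\log x-\log y|\le\frac2p|x-y|^{p/2}\min(x,y)^{-p/2}$. Apply this to the two norms and use Cauchy–Schwarz, together with $\mathbb E\min(\|A^n\|,\|A'^n\|)^{-p}\le2C^n$ and $\sqrt{2n}\le2^n$. ∎

For $0<t\le1$, a *$t$-norm* on $\mathbb R^d$ is a subadditive function $h$, positive away from $0$, with $h(cv)=|c|^th(v)$. Such a function is continuous. It is essential that the constants in the next lemma do not depend on $t$.

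**Lemma 3.2.** *For every $t$-norm $h$ on $\mathbb R^d$ there is $P\in\mathrm{GL}_d(\mathbb R)$ with*
$$d^{-1}\|Pv\|^t\le h(v)\le d\,\|Pv\|^t.$$
*If also $\mathbb E\,h(gv)\le r\,h(v)$ for all $v$, then $\mathbb E\|PA^nP^{-1}\|^t\le d^2r^n$ for all $n$.*

*Proof.* We use Auerbach's argument. Choose $v_1,\dots,v_d$ in the compact set $\{h=1\}$ maximizing $|\det(v_1,\dots,v_d)|$. Cramer's rule and subadditivity give
$$\max_i|x_i|^t\le h\Big(\sum_ix_iv_i\Big)\le\sum_i|x_i|^t.$$
Define $P$ by $Pv_i=e_i$. The last claim follows from
$$\|PA^nP^{-1}\|^t\le\sum_i\|PA^nv_i\|^t\le d\sum_ih(A^nv_i).\qquad∎$$

The next bound does not depend on the conjugacy $P$. Put $D_1=1$ and $D_d=4D_{d-1}+3$.

**Lemma 3.3.** *Let $X_1,\dots,X_k\in\mathrm{Mat}_d(\mathbb R)$, and write $X_{j,i}=X_j\cdots X_{i+1}$ for $0\le i\le j\le k$, with $X_{i,i}=I$. Suppose that $M\ge1$ and $P\in\mathrm{GL}_d(\mathbb R)$ satisfy $\|X_i\|\le M$ and $\|PX_{j,i}P^{-1}\|\le M$ for all indices. Then $\|X_{j,i}\|\le(2kM)^{D_d}$ for all $i\le j$.*

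*Proof.* We use induction on $d$, the case $d=1$ being clear. By the singular value decomposition, we may assume $P=\operatorname{diag}(s_1,\dots,s_d)$ with $s_1\ge\dots\ge s_d>0$. Put $\Gamma=2kM^2$. If $s_r/s_{r+1}\le\Gamma$ for all $r$, then $\|X_{j,i}\|\le\Gamma^{d-1}M\le(2kM)^{2d-1}$, which suffices.

Otherwise, split $\mathbb R^d=\mathbb R^r\oplus\mathbb R^{d-r}$ at an index with $s_r/s_{r+1}>\Gamma$. Write $P=P_1\oplus P_2$ and denote blocks by superscripts. Since $\|P_1^{-1}\|\|P_2\|\le\Gamma^{-1}$,
$$\|P_1X^{12}_{j,i}P_2^{-1}\|\le M,\qquad\|X^{12}_{j,i}\|\le M/\Gamma,\qquad\|P_2X_l^{21}P_1^{-1}\|\le M/\Gamma.\tag{3.2}$$
Let $U_{j,i}=X_j^{11}\cdots X^{11}_{i+1}$ and $V_{j,i}=X_j^{22}\cdots X_{i+1}^{22}$. Expanding the products gives, with sums over $i<l\le j$,
$$\begin{aligned}
X^{11}_{j,i}&=U_{j,i}+\sum_lX^{12}_{j,l}\,X^{21}_l\,U_{l-1,i},\\
X^{22}_{j,i}&=V_{j,i}+\sum_lV_{j,l}\,X^{21}_l\,X^{12}_{l-1,i},\\
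X^{21}_{j,i}&=\sum_lX^{22}_{j,l}\,X^{21}_l\,U_{l-1,i}.
\end{aligned}$$
Let $S=\max_{i\le j}\|P_1U_{j,i}P_1^{-1}\|$. The first identity and (3.2) give $S\le M+kM^2\Gamma^{-1}S$, so $S\le2M$. In the same way, the second gives $\|P_2V_{j,i}P_2^{-1}\|\le2M$. By the induction hypothesis,
$$\|U_{j,i}\|,\ \|V_{j,i}\|\le M':=(4kM)^{D_{d-1}}.$$
Now estimate the three identities without conjugating. They give $\|X^{11}_{j,i}\|,\|X^{22}_{j,i}\|\le\frac32M'$ and $\|X^{21}_{j,i}\|\le\frac32kMM'^2$. Also $\|X^{12}_{j,i}\|\le1$. Hence
$$\|X_{j,i}\|\le6kMM'^2\le(2kM)^{4D_{d-1}+3}.\qquad∎$$

In the next two statements, $\theta$ is any probability measure on $\mathrm{Mat}_d(\mathbb R)$, expectations refer to $\theta$, and $D=D_d$.

**Lemma 3.4.** *Let $0<u\le1$ with $\bar\Theta_u(\theta)<\infty$, and let $\lambda\ge\Lambda_\theta(u)$ be real. Then for all $k\ge1$,*
$$\mathbb E\|e^{-k\lambda}A^k\|^{u/D}\le6d^2k^3\max\{1,\mathbb E\|e^{-\lambda}g\|^u\}.$$

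*Proof.* By continuity in $\lambda$ and rescaling, we may assume $\Lambda_\theta(u)<\lambda=0$. Then $h(v)=\sum_{n\ge0}\mathbb E\|A^nv\|^u$ is a $u$-norm with $\mathbb E\,h(gv)\le h(v)$. Take $P$ from Lemma 3.2. Let $M$ be the maximum of $1$, the norms $\|g_i\|$, and the norms $\|Pg_j\cdots g_iP^{-1}\|$ for $1\le i\le j\le k$. Then
$$\mathbb EM^u\le1+k\,\mathbb E\|g\|^u+k^2d^2.$$
Lemma 3.3 gives $\|A^k\|^{u/D}\le2kM^u$, and the claim follows. ∎

Iterating over scales removes the factor $k^3$.

**Proposition 3.5.** *Let $0<u_0\le1$ with $\bar\Theta_{u_0}(\theta)<\infty$, and suppose that $\Lambda_\theta(u)\le\lambda+u/u_0^2$ for all $0<u\le u_0$. Then for every $0<s\le u_0$ there is an integer $n\ge1$ such that*
$$\Big(\frac{u_0}{2Ds}\Big)^2\le n\le\Big(\frac{u_0}s\Big)^2,\qquad\mathbb E\|e^{-n\lambda}A^n\|^s\le\max\{c_d,\mathbb E\|e^{-\lambda}g\|^{u_0}\},$$
*where $c_d\ge1$ depends only on $d$.*

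*Proof.* Put $J=2D$, $n_l=J^{2l}$, $u_l=u_0J^{-l}$ and
$$y_l=\max\{1,\mathbb E\|e^{-n_l\lambda}A^{n_l}\|^{u_l}\}.$$
Since $n_lu_l^2=u_0^2$, we have $\Lambda_{\theta^{n_l}}(u_l)\le n_l\lambda+1/u_l$. Apply Lemma 3.4 to $\theta^{n_l}$ with this upper bound and $k=J^2$. As $u_l/D=2u_{l+1}$, it gives
$$\mathbb E\|e^{-n_{l+1}\lambda}A^{n_{l+1}}\|^{2u_{l+1}}\le c_d\,y_l,\qquad c_d:=6d^2J^6e^{J^2/D}.$$
By Cauchy–Schwarz, $y_{l+1}\le\sqrt{c_dy_l}$. Hence $y_l\le\max\{c_d,y_0\}$ for all $l$. Take $n=n_l$ for the largest $l$ with $u_l\ge s$, and use Jensen's inequality. ∎

## 4. Tame spaces of measures

Let $\pi:\mathbb R^m\to\mathbb R^d$, with $d\ge1$, be a linear surjection whose kernel is invariant for $\nu$. Define $\tilde g$ by $\tilde g\pi=\pi g$. We call the law $\tilde\nu$ of $\tilde g$ a *factor* of $\nu$, and write $\tilde A^n$ for its products. Every eigenvalue of $\tilde A^n$ is an eigenvalue of $A^n$. Moreover,
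$$L_1(\tilde\nu)\le L_1(\nu),\qquad\Lambda_{\tilde\nu}\le\Lambda_\nu,\qquad\Lambda_{\wedge^2\tilde\nu}\le\Lambda_{\wedge^2\nu}.$$

**Definition 4.1.** A set $\mathcal F\subset\mathcal M^p_C$ is *tame* if there are $0<q<p$ and $B\ge C$ with the following property. For every $\nu\in\mathcal F$ and $0<t\le q$, there are a factor $\tilde\nu$ of $\nu$ and a continuous function $h$ on $\mathbb R^d$ such that:

- **(T1)** $\bar\Theta_q(\tilde\nu)\le B$ and $\underline\Theta_q(\tilde\nu)\le e^{B/t}$;
- **(T2)** $B^{-1}\|v\|^t\le h(v)\le B\|v\|^t$ for all $v$;
- **(T3)** $\int h(gv)\,d\tilde\nu(g)=e^{t\Lambda_\nu(t)}h(v)$ for all $v$.

We show that both sets in Theorem 2.1 are tame. The function $h$ comes from a standard eigenmeasure construction.

**Lemma 4.1.** *Let $\nu\in\mathcal M^p_C$, $0<t\le p$ and $r=e^{t\Lambda_\nu(t)}$. There is a probability measure $\rho$ on the unit sphere such that $h_0(v):=\int|\langle\xi,v\rangle|^td\rho(\xi)$ satisfies, for all $n$ and $v$,*
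$$\mathbb E\,h_0(A^nv)=r^nh_0(v),\qquad\int\mathbb E\|(A^n)^T\xi\|^t\,d\rho(\xi)=r^n.\tag{4.1}$$

*Proof.* Identify continuous functions on the sphere with positively $t$-homogeneous continuous functions on $\mathbb R^m$. Consider the positive operator $T\phi(\xi)=\int\phi(g^T\xi)\,d\nu(g)$, and let $\rho_0=\sum_i\delta_{e_i}$. The mass of $T^{*n}\rho_0$ lies between $\mathbb E\|A^n\|^t\ge r^n$ and $m\,\mathbb E\|A^n\|^t$.

Thus $\rho_z=\sum_{n\ge0}z^{-n}T^{*n}\rho_0$ is finite for $z>r$, and its mass tends to infinity as $z\downarrow r$. Since $T^*\rho_z=z(\rho_z-\rho_0)$, any limit $\rho$ of the normalized measures satisfies $T^*\rho=r\rho$. Test $T^{*n}\rho=r^n\rho$ on $|\langle\cdot,v\rangle|^t$ and on $\|\cdot\|^t$ to obtain (4.1). ∎

**Proposition 4.2.** *The space $\mathcal B^p_C$ is tame.*

*Proof.* Put $q=p/(2m)$, and fix $\nu\in\mathcal B^p_C$ and $0<t\le q$. Write $\|f\|_p=(\mathbb E|f|^p)^{1/p}$. Every matrix coefficient satisfies
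$$\|f\|_p^t\le C\,\mathbb E|f|^t.\tag{4.2}$$
To see this, normalize $\|f\|_p=1$, so that $\mathbb E|f|^t\le1$. With $\vartheta=p/(2(p-t))\in[\frac12,1]$, inequality (2.1) and Hölder's inequality give
$$C^{-1/2}\le\mathbb E|f|^{p/2}\le(\mathbb E|f|^t)^\vartheta\le(\mathbb E|f|^t)^{1/2}.$$

Take $h_0$ and $r\in[C^{-1},C]$ from Lemma 4.1. The proper subspace $N=\{h_0=0\}$ is invariant by (4.1). Identify $\mathbb R^m/N$ isometrically with $N^\perp\cong\mathbb R^d$, and let $\bar g$ be the induced map. Then $h_0$ is a $t$-norm on $\mathbb R^d$ with $\mathbb E\,h_0(\bar gv)=rh_0(v)$.

Take $P$ from Lemma 3.2. After replacing $P$ by $(P^TP)^{1/2}$ and changing the orthonormal basis, we have $P=\operatorname{diag}(s_1,\dots,s_d)$ with $s_1\ge\dots\ge s_d>0$. The entries $\bar g_{ij}$ are matrix coefficients of $g$, and $\mathbb E\|P\bar gP^{-1}\|^t\le m^2C$. Using (4.2) for the second bound, we get
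$$\|\bar g_{ij}\|_p\le C^{1/p},\qquad\frac{s_i}{s_j}\|\bar g_{ij}\|_p\le R:=(m^2C^2)^{1/t}.\tag{4.3}$$

We now shorten each gap of $P$ by the factor $R$. Define $P'=\operatorname{diag}(s_1',\dots,s_d')$ by
$$s_d'=s_d,\qquad\frac{s_i'}{s'_{i+1}}=\max\Big\{1,\frac{s_i}{R\,s_{i+1}}\Big\}.$$
Then $1\le s_i/s_i'\le R^m$. Moreover,
$$\frac{s_i'}{s_j'}\le\max\Big\{1,\frac{s_i}{R\,s_j}\Big\}\quad\text{for all }i,j.\tag{4.4}$$
This is clear for $i\ge j$. For $i<j$, no consecutive ratio has increased, and either all the new ratios between $i$ and $j$ equal $1$, or one of the old ratios has been divided by $R$.

Put $\tilde g=P'\bar gP'^{-1}$ and $h(v)=h_0(P'^{-1}v)$. Property (T3) holds. Property (T2) holds with the constant
$$B_0=mR^{mt}=m(m^2C^2)^m.$$
By (4.3) and (4.4), $\mathbb E|\tilde g_{ij}|^p\le C$, so $\bar\Theta_p(\tilde\nu)\le m^2C$.

It remains to bound the negative moment. Under (B1), the eigenvalues of $\tilde g$ have modulus at least $\|g^{-1}\|^{-1}$. Hence
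$$\|\tilde g^{-1}\|\le\|\tilde g\|^{d-1}|\det\tilde g|^{-1}\le\|\tilde g\|^{d-1}\|g^{-1}\|^d,$$
and Cauchy–Schwarz gives $\underline\Theta_q(\tilde\nu)\le mC$.

Under (B2), let $v$ be a unit vector. By (T2) and (T3), $\mathbb E\|\tilde gv\|^t\ge(B_0^2C)^{-1}$. So some coordinate $f$ of $\tilde gv$ has $\mathbb E|f|^t\ge(mB_0^2C)^{-1}$. This $f$ is a matrix coefficient of $g$, and therefore
$$\mathbb E\|\tilde gv\|^{-p}\le\mathbb E|f|^{-p}\le\frac C{\mathbb E|f|^p}\le C(mB_0^2C)^{p/t}.$$
In both cases Jensen's inequality gives (T1), with $B$ depending only on $m$ and $C$. ∎

**Proposition 4.3.** *If $\mu\in\mathcal M^p_C$ has slow quotients, then some neighborhood of $\mu$ in $\mathcal M^p_C$ is tame.*

*Proof.* *Step 1: $L_1$ is lower semicontinuous at $\mu$.* This is the argument of [FK]. Let $\nu_k\to\mu$. A fixed nonzero vector is almost surely not killed, so the projective Markov chain of $\nu_k$ is well defined and Feller. Let $\eta_k$ be a stationary measure for it. Using unit representatives, stationarity gives
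$$\beta(\nu_k,\eta_k):=\iint\log\|gv\|\,d\nu_k\,d\eta_k\le L_1(\nu_k).$$
Pass to a subsequence with $\eta_k\to\eta$. The projective action and $\log\|gv\|$ are continuous outside the $\mu\times\eta$-null set $\{gv=0\}$. The moment bounds make $\log\|gv\|$ uniformly integrable. Hence $\eta$ is $\mu$-stationary and $\beta(\nu_k,\eta_k)\to\beta(\mu,\eta)$.

Suppose that $\beta(\mu,\eta)<L_1(\mu)$. Then some ergodic stationary measure has a value $\beta<L_1(\mu)$. The subspace
$$E=\Big\{v:\limsup_{n\to\infty}\tfrac1n\log\|A^nv\|\le\beta\ \text{ almost surely}\Big\}$$
is nonzero by Birkhoff's theorem and invariant by Fubini's theorem. It satisfies $L_1(\mu|_E)\le\beta$. So $E$ is proper, and Lemma 3.1 gives $L_1(\mu/E)=L_1(\mu)$, a contradiction.

*Step 2: $h_0$ is bounded below.* We claim that the functions $h_0$ of Lemma 4.1 have a common positive lower bound on the unit sphere, for $\nu$ near $\mu$ and $t$ small. Since $h_0\le1$ there, this proves the proposition with $\tilde\nu=\nu$ and $h=h_0$.

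If the claim fails, there are $\nu_k\to\mu$, $t_k\to0$, eigenmeasures $\rho_k\to\rho$ and unit vectors $v_k\to v$ such that the corresponding functions satisfy $h_k(v_k)\to0$. The first identity in (4.1) and the inequality $\min(1,|x|)\le|x|^{t_k}$ give
$$\iint\min(1,|\langle\xi,gv\rangle|)\,d\mu^n(g)\,d\rho(\xi)=0\qquad(n\ge0).$$
Thus the smallest $\mu$-invariant subspace $E$ containing $v$ is orthogonal to $\operatorname{supp}\rho$. In particular, $E\ne\{0\},\mathbb R^m$.

The function $s\mapsto(x^s-1)/s$ is nondecreasing. For fixed $0<s<p$ and large $k$, the second identity in (4.1) therefore gives
$$\iint\frac{\|g^T\xi\|^s-1}s\,d\nu_k^n\,d\rho_k\ge\frac{e^{nt_k\Lambda_{\nu_k}(t_k)}-1}{t_k}\ge nL_1(\nu_k).$$
Let $k\to\infty$, using Step 1 and uniform integrability. Then let $s\downarrow0$, using monotone convergence. We obtain
$$\iint\log\|g^T\xi\|\,d\mu^n\,d\rho\ge nL_1(\mu).$$
For a unit vector $\xi\perp E$, the number $\|g^T\xi\|$ is at most the norm of $g$ on $\mathbb R^m/E$. Hence $L_1(\mu/E)\ge L_1(\mu)$, a contradiction. ∎

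## 5. Uniform convergence of the moment exponents

From now on, $\mathcal F$ is a tame set with constants $q$ and $B$. All constants in this section depend only on $m,p,C,q,B$.

**Proposition 5.1.** *There is $K_0\ge1$ with the following property. Let $\nu\in\mathcal F$ and $0<2t\le u_0\le q$, and suppose that*
$$\Lambda_\nu(u)\le\Lambda_\nu(t)+u/u_0^2\qquad(0<u\le u_0).\tag{5.1}$$
*Let $\tilde\nu$ be the factor associated with $(\nu,t)$. Then there is an integer $1\le n\le t^{-2}$ such that*
$$L_1(\nu)\ \ge\ \inf_{\|v\|=1}\frac1n\,\mathbb E\log\|\tilde A^nv\|\ \ge\ \Lambda_\nu(t)-K_0\,\frac t{u_0^2}.$$

*Proof.* The first inequality holds for every $n$, because $\inf_v\mathbb E\log\|\tilde A^nv\|$ is superadditive in $n$ and $L_1(\tilde\nu)\le L_1(\nu)$.

Put $\lambda=\Lambda_\nu(t)$. For $v\ne0$, define
$$M_k=e^{-kt\lambda}\,\frac{h(\tilde A^kv)}{h(v)}.$$
By (T1)–(T3), this is an almost surely positive martingale with $M_0=1$. Apply Proposition 3.5 to $\tilde\nu$ with $s=2t$. Together with (T1), (T2) and (3.1), it gives a constant $S\ge1$ and an integer $n$ such that
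$$\Big(\frac{u_0}{4D_mt}\Big)^2\le n\le t^{-2},\qquad\mathbb EM_n^2\le S\quad\text{for every }v\ne0.\tag{5.2}$$

We count how often the martingale halves. Let $\tau_0=0$ and
$$\tau_{j+1}=\min\{k>\tau_j:M_k<M_{\tau_j}/2\},\qquad\mathcal N=\max\{j:\tau_j\le n\}.$$
Optional stopping and Cauchy–Schwarz give
$$1=\mathbb EM_{\tau_1\wedge n}\le\tfrac12+\sqrt{S\,\mathbb P(\tau_1>n)}.$$
So $\mathbb P(\tau_1>n)\ge1/(4S)$ for every starting vector. By the strong Markov property, $\mathbb P(\mathcal N\ge j)\le(1-1/(4S))^j$. Hence $\mathbb E\mathcal N\le4S$.

Next we control the jumps $Y_k=\log(M_{k-1}/M_k)$. We have $M_{\tau_j-1}\ge M_{\tau_{j-1}}/2$ for $1\le j\le\mathcal N$, and $M_n\ge M_{\tau_{\mathcal N}}/2$. Thus, for any $y\ge0$,
$$\begin{aligned}-\log M_n&\le(\mathcal N+1)\log2+\sum_{j=1}^{\mathcal N}Y_{\tau_j}\\&\le(\mathcal N+1)\log2+\mathcal Ny+\sum_{k=1}^n(Y_k-y)^+.\end{aligned}\tag{5.3}$$
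By (T2),
$$Y_k\le t\ell+2\log B-t\log\frac{\|\tilde A^kv\|}{\|\tilde A^{k-1}v\|}.$$
So (T1) gives $\mathbb Ee^{qY_k/t}\le e^{K_1/t}$, where $K_1=\ell+2\log B+B$. Choose $y=(K_1+t\log n)/q$. Since $x^+\le(t/q)e^{qx/t}$, the last sum in (5.3) has expectation at most $t/q\le1$. Since $n\le t^{-2}$, we also have $y\le(K_1+2)/q$.

It follows that $\mathbb E\log M_n\ge-K_2$ for a constant $K_2$. For a unit vector $v$, property (T2) now yields
$$\frac1n\,\mathbb E\log\|\tilde A^nv\|\ge\lambda-\frac{K_2+2\log B}{nt}.$$
The lower bound for $n$ in (5.2) finishes the proof. ∎

**Theorem 5.2.** *There are $0<\gamma_0\le\frac12$ and $H\ge1$ such that*
$$0\le\Lambda_\nu(t)-L_1(\nu)\le Ht^{\gamma_0}\qquad(\nu\in\mathcal F,\ 0<t\le q).$$

*Proof.* Set
$$\gamma_0=\min\Big\{\frac1{2K_0},\frac1{8\ell+2}\Big\},\qquad H=\max\Big\{\frac{2\ell+1}{q^{\gamma_0}},\frac1{\gamma_0q^2}\Big\}.$$
The function $\Delta(u)=\Lambda_\nu(u)-L_1(\nu)$ is continuous on $(0,q]$ and takes values in $[0,2\ell]$. In particular, $\Delta(q)<Hq^{\gamma_0}$. If the assertion fails for $\nu$, there is a largest $t\in(0,q)$ with $\Delta(t)=Ht^{\gamma_0}$. Define $u_0$ by
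$$u_0^{-2}=\gamma_0Ht^{\gamma_0-1}=\gamma_0\Delta(t)/t.$$
Then $u_0\le q$ by the choice of $H$. Also $2t\le u_0$, because $4t^2u_0^{-2}\le8\gamma_0\ell\le1$.

For $t\le u\le q$, the maximality of $t$ and concavity give
$$\Delta(u)\le Hu^{\gamma_0}\le\Delta(t)+(u-t)/u_0^2.$$
For $u\le t$ we have $\Delta(u)\le\Delta(t)$. So (5.1) holds, and Proposition 5.1 gives
$$\Delta(t)\le K_0t/u_0^2=K_0\gamma_0\Delta(t)\le\Delta(t)/2.$$
This contradicts $\Delta(t)>0$. ∎

**Corollary 5.3.** *Estimate (2.2) holds on $\mathcal F$ with $\gamma=\gamma_0/2$, and $L_1$ is log-Hölder on $\mathcal F$ with the same exponent.*

*Proof.* Lemma 3.4 and Jensen's inequality give
$$a_n(\nu)\le n\Lambda_\nu(t)+\frac{D_m}t\log(6m^2n^3C^2).$$
Take $t=qn^{-1/2}$ and apply Theorem 5.2 to obtain (2.2). Writing $W=W_p(\nu,\nu')$, Lemma 3.1 then gives, for all $n\ge1$,
$$|L_1(\nu)-L_1(\nu')|\le Kn^{-\gamma}+\tfrac2p(2C)^nW^{1/2}.$$
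For small $W$, choose $n=\lfloor\log(1/W)/(4\log2C)\rfloor$. For the remaining values of $W$, use (3.1). ∎

## 6. Large deviations

Let $\mu\in\mathcal F$ satisfy $L_1(\mu)>L_2(\mu)$. Fix $\kappa>0$ with $L_1(\wedge^2\mu)<2L_1(\mu)-\kappa$. There are $0<u\le q/2$ and $n_1\ge1$ such that
$$\mathbb E_\mu\|\wedge^2A^{n_1}\|^u<e^{n_1u(2L_1(\mu)-\kappa)}.$$
Both sides are continuous functions of the measure on $\mathcal F$: the left because $2u<p$, and the right by Corollary 5.3. So $\mu$ has a neighborhood $\mathcal V$ in $\mathcal F$ on which
$$\Lambda_{\wedge^2\nu}(u)\le2L_1(\nu)-\kappa.\tag{6.1}$$

*Proof of Theorem 2.5.* By Propositions 4.2 and 4.3, the sets in Theorem 2.1 are tame, so we may use the neighborhood $\mathcal V$ above. Fix $0<\varepsilon\le\kappa/20$. Let $\nu\in\mathcal V$ and $L=L_1(\nu)$. The constants $K,c>0$, and the meaning of "large $n$", may depend on $\varepsilon$ but not on $\nu$.

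*Step 1: upper bounds.* Consider any factor $\theta$ of $\nu$ with $\bar\Theta_q(\theta)\le B$. The measure $\nu$ itself is one. By Theorem 5.2, $\Lambda_\theta(t)\le L+\varepsilon/2$ for a fixed small $t$. Apply Lemma 3.4 to $\theta$, and also to $\wedge^2\theta$ using (6.1). Markov's inequality gives
$$\mathbb P_\theta\big(\|A^n\|>e^{n(L+\varepsilon)}\big)+\mathbb P_\theta\big(\|\wedge^2A^n\|>e^{n(2L-10\varepsilon)}\big)\le Ke^{-cn}.\tag{6.2}$$
For a one-dimensional factor, the second event is empty.

*Step 2: a lower bound for an adapted factor.* Fix $t$ so small that $K_0Ht^{\gamma_0}\le\varepsilon/4$ and that $u_0:=(t^{1-\gamma_0}/H)^{1/2}$ satisfies $2t\le u_0\le q$. Theorem 5.2 implies (5.1), since $Hs^{\gamma_0}\le s/u_0^2$ for $s\ge t$.

Let $\tilde\nu$ be the factor associated with $(\nu,t)$. By Proposition 5.1, there is $n_0\le t^{-2}$ such that, for every unit vector $v$,
$$Z:=\log\|\tilde A^{n_0}v\|-n_0(L-\varepsilon/2)\quad\text{satisfies}\quad\mathbb EZ\ge\varepsilon/4.$$
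As $t$ is fixed, (T1) bounds $\mathbb Ee^{q|Z|}$ uniformly in $\nu$ and $v$. So for a fixed small $s\in(0,q/2]$,
$$\mathbb Ee^{-sZ}\le1-s\varepsilon/4+Ks^2\le1.$$
Submultiplicativity gives $\underline\Theta_s(\tilde\nu^n)\le Ke^{-sn(L-\varepsilon/2)}$ for all $n$. Hence
$$\mathbb P\big(\|\tilde A^n\|<e^{n(L-\varepsilon)}\big)\le Ke^{-cn}.\tag{6.3}$$

*Step 3: return to the original coordinates.* We have no bound on the change of coordinates, so we pass through eigenvalues. For related comparisons of norm and spectral radius, see [AS]. Put
$$X=e^{-nL}\tilde g_n\cdots\tilde g_1,\qquad Y=e^{-nL}\tilde g_{2n}\cdots\tilde g_{n+1}.$$
Both $XY$ and $YX$ have the law of $e^{-2nL}\tilde A^{2n}$. By (6.2) and (6.3), outside an event of probability at most $Ke^{-cn}$,
$$\begin{gathered}e^{-\varepsilon n}\le\|X\|,\|Y\|\le e^{\varepsilon n},\qquad\|XY\|,\|YX\|\ge e^{-2\varepsilon n},\\ \|\wedge^2X\|,\|\wedge^2Y\|\le e^{-10\varepsilon n}.\end{gathered}$$
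Let $x,y$ be the leading rank-one terms in the singular value decompositions of $X,Y$. Then $\|X-x\|,\|Y-y\|\le e^{-9\varepsilon n}$. So $xy$ and $yx$ lie within $2e^{-8\varepsilon n}$ of $XY$ and $YX$ respectively. Rank-one matrices satisfy
$$|\operatorname{tr}(yx)|\,\|x\|\,\|y\|=\|xy\|\,\|yx\|.$$
For large $n$, it follows that
$$|\operatorname{tr}(YX)|\ge\tfrac14e^{-6\varepsilon n}-2me^{-8\varepsilon n}\ge me^{-8\varepsilon n}.$$
Thus $\tilde A^{2n}$ has an eigenvalue of modulus at least $e^{2n(L-4\varepsilon)}$. So does $A^{2n}$, and therefore $\|A^{2n}\|\ge e^{2n(L-4\varepsilon)}$.

For odd times, use $\|A^{2n-1}\|\ge\|A^{2n}\|/\|g_{2n}\|$ and $\mathbb P(\|g_{2n}\|>e^{\varepsilon n})\le Ce^{-p\varepsilon n}$. After enlarging $K$ to cover small $n$, we obtain
$$\mathbb P_\nu\big(\|A^n\|<e^{n(L-5\varepsilon)}\big)\le Ke^{-cn}\qquad(n\ge1).$$
Since $\varepsilon$ can be arbitrarily small, this and (6.2) prove the theorem. ∎

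## 7. Continuity of the Lyapunov exponents

*Proof of Theorem 2.1.* The set $\mathcal F$ is tame by Propositions 4.2 and 4.3. Part (a) is Corollary 5.3.

For (b), take $\kappa$ and $\mathcal V$ from Section 6, and put $\varepsilon=\kappa/20$. For $\nu\in\mathcal V$, let $X_1,\dots,X_4$ be the four consecutive blocks of length $n$ in $A^{4n}$, each multiplied by $e^{-nL_1(\nu)}$. By Theorem 2.5 and (6.2), the following hold outside an event of probability at most $Ke^{-cn}$:

- every product of $j$ consecutive blocks has norm in $[e^{-j\varepsilon n},e^{j\varepsilon n}]$;
- each $X_i$ lies within $e^{-9\varepsilon n}$ of a rank-one matrix $x_i$ of the same norm.

Replacing the $X_i$ by the $x_i$ changes the norm of each such product by a relative error of at most $4e^{-2\varepsilon n}$. The quantity
$$Z_n=\log\frac{\|X_4X_3X_2X_1\|\,\|X_3\|\,\|X_2\|}{\|X_4X_3\|\,\|X_3X_2\|\,\|X_2X_1\|}$$
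vanishes for rank-one matrices. So $|Z_n|\le Ke^{-2\varepsilon n}$ outside the exceptional event, for large $n$.

The bound $\mathbb Ee^{p|\log\|A^n\||}\le2C^n$ implies $\mathbb EZ_n^2\le Kn^2$. Applying Cauchy–Schwarz on the exceptional event and adjusting the constants, we get
$$|a_{4n}(\nu)-3a_{2n}(\nu)+2a_n(\nu)|=|\mathbb EZ_n|\le Ke^{-cn}.$$
Put $b_n=(a_{2n}-a_n)/n$. Then $|b_{2n}-b_n|\le Ke^{-cn}$ on $\mathcal V$, and $b_n\to L_1$. Summing over the scales $2^jn$ gives $|b_n-L_1|\le Ke^{-cn}$ on $\mathcal V$.

For $\nu,\nu'\in\mathcal V$ and $W=W_p(\nu,\nu')$, Lemma 3.1 now gives
$$|L_1(\nu)-L_1(\nu')|\le2Ke^{-cn}+\tfrac4p(2C)^{2n}W^{1/2}.$$
For small $W$, choose $n=\lfloor\log(1/W)/(8\log2C)\rfloor$. For the remaining values, use (3.1). ∎

*Proof of Proposition 2.2.* Let $E\ne\{0\},\mathbb R^m$ be invariant with $L_1(\mu/E)=L_1(\mu)$. Let $S_\varepsilon$ act as $e^{-\varepsilon}$ on $E$ and as the identity on $E^\perp$, and let $\mu_\varepsilon$ be the law of $S_\varepsilon g$. Then $\mu_\varepsilon\to\mu$ as $\varepsilon\to0$, and both moments of $\mu_\varepsilon$ are less than $C'$ for small $\varepsilon>0$. Moreover,
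$$L_1(\mu_\varepsilon)=L_1(\mu),\qquad L_1(\mu_\varepsilon|_E)\le L_1(\mu)-\varepsilon.$$

Fix a unit vector $e\in E$. Let $\zeta$ be the law of the map $v\mapsto\langle\xi,v\rangle e$, with $\xi$ uniform on the sphere. Both moments of $\zeta$ are finite because $p<1$. So $\nu_\delta=(1-\delta)\mu_\varepsilon+\delta\zeta$ lies in $\mathcal M^p_{C'}$ for small $\delta>0$, and $\nu_\delta\to\mu_\varepsilon$ as $\delta\to0$.

The subspace $E$ is invariant for $\nu_\delta$, and $\nu_\delta/E$ has an atom at the zero matrix. By Lemma 3.1,
$$\limsup_{\delta\to0}L_1(\nu_\delta)=\limsup_{\delta\to0}L_1(\nu_\delta|_E)\le L_1(\mu_\varepsilon|_E)\le L_1(\mu_\varepsilon)-\varepsilon.$$
Hence $L_1$ is discontinuous at $\mu_\varepsilon$. ∎

*Proof of Corollary 2.3.* If all weights are at least $w$, every function $f$ satisfies
$$\int|f|\,d\nu\le\max_i|f(g_i)|\le w^{-2}\Big(\int|f|^{1/2}d\nu\Big)^2.$$
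So on a compact set of parameters, the measures $\wedge^j\nu$ lie in a single space $\mathcal B^1_C$. They depend on the parameters in a Lipschitz way for $W_1$. Apply Theorem 2.1 to them. For $j<m$, the first gap of $\wedge^j\nu$ is $L_j(\nu)-L_{j+1}(\nu)$. ∎

*Proof of Corollary 2.4.* We use [Ba, Theorem A]. It states that if a compactly supported $\mu$ on $\mathrm{GL}_d(\mathbb R)$ has $L_1(\mu)>L_2(\mu)$, then there are $K,\alpha>0$ such that $|L_1(\nu)-L_1(\mu)|\le K\delta_{\mathcal T}(\nu,\mu)^\alpha$ for all compactly supported $\nu$ close enough to $\mu$.

Write $S_j=L_1+\dots+L_j$, with $S_0=0$, and let $\delta=\delta_{\mathcal T}(\nu,\mu)$ be small. The supports lie in a fixed compact subset of $\mathrm{GL}_m(\mathbb R)$, on which the maps $\wedge^j$ are Lipschitz. By Remark 2.1, estimate (2.2) applies to $\wedge^j\mu$. With Lemma 3.1, this gives
$$S_j(\nu)\le\frac{a_n(\wedge^j\nu)}n\le S_j(\mu)+Kn^{-\gamma}+K(2C)^n\delta^{1/2}.$$
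Choosing $n$ as in Corollary 5.3, we get $S_j(\nu)\le S_j(\mu)+K(\log1/\delta)^{-\gamma}$ for all $j$.

Call $j$ a vertex if $j\in\{0,m\}$ or $L_j(\mu)>L_{j+1}(\mu)$. At each vertex,
$$S_j(\nu)\ge S_j(\mu)-K\delta^\alpha.$$
For $0<j<m$, this is the quoted theorem applied to $\wedge^j\mu$. For $j=m$, it follows from $S_m(\nu)=\int\log|\det g|\,d\nu$. Between consecutive vertices, $j\mapsto S_j(\mu)$ is affine and $j\mapsto S_j(\nu)$ is concave. So the lower bound holds for every $j$. Finally, $L_j=S_j-S_{j-1}$. ∎

## 8. Applications

### 8.1. Example 1

Let $\sigma$ be any probability measure on the real symmetric $m\times m$ matrices with $\int\|s\|^rd\sigma(s)<\infty$ for some $0<r\le1$. The Schrödinger operator on a strip, with i.i.d. potential of law $\sigma$ and coupling $\lambda$, has transfer matrices
$$A_{\lambda,E}(s)=\begin{bmatrix}\lambda s-EI&-I\\ I&0\end{bmatrix}.$$
We make no assumption on the group they generate.

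**Proposition 8.1.** *All Lyapunov exponents of this cocycle are log-Hölder in $(\lambda,E)$ on bounded subsets of $\mathbb R^2$. The sum $L_1+\dots+L_m$ is locally Hölder on the set $\{L_m>0\}$.*

*Proof.* Put $p=r/m$. The entries of $\wedge^jA_{\lambda,E}(s)^{\pm1}$ are polynomials in $s$ of degree at most $m$, with coefficients polynomial in $(\lambda,E)$. Polynomials of degree at most $m$ form a finite-dimensional subspace of $L^p(\sigma)$. By Remark 2.1, inequality (2.1) holds on this subspace with a single constant.

For bounded parameters, the laws of $\wedge^jA_{\lambda,E}$ therefore lie in one space $\mathcal B^p_C$. They are $p$-Hölder in $(\lambda,E)$ for $W_p$. Apply Theorem 2.1, noting that $L_{m+1}=-L_m$ because the matrices are symplectic. ∎

### 8.2. Example 2

Let $g=UV$, where $U$ and $V$ are jointly Gaussian matrices of sizes $m\times k$ and $k\times m$. The means and covariances are arbitrary, and the covariances may be degenerate. For $k<m$, all these matrices $g$ are singular. Let $\mathcal G_C$ be the set of their laws that belong to $\mathcal M^{1/4}_C$.

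**Proposition 8.2.** *For the distance $W_{1/4}$, the exponent $L_1$ is log-Hölder on $\mathcal G_C$, and locally Hölder on the subset where $L_1>L_2$.*

*Proof.* A matrix coefficient $f$ of $g$ is a polynomial of degree at most two in a standard Gaussian vector. If $f\not\equiv0$, the Carbery–Wright inequality [CW] gives
$$\mathbb P\big(|f|\le\varepsilon\|f\|_{L^2}\big)\le c\,\varepsilon^{1/2}\qquad(\varepsilon>0),$$
with an absolute constant $c$. Hence $\mathbb E|f|^{-1/4}\le c'\|f\|_{L^2}^{-1/4}$, while $\mathbb E|f|^{1/4}\le\|f\|_{L^2}^{1/4}$. So (B2) holds, and $\mathcal G_C\subset\mathcal B^{1/4}_{\max(C,c')}$. Apply Theorem 2.1. ∎

## References

[AS] R. Aoun, C. Sert, *Law of large numbers for the spectral radius of random matrix products*, arXiv:1908.07469.

[AEV] A. Avila, A. Eskin, M. Viana, *Continuity of the Lyapunov exponents of random matrix products*, arXiv:2305.06009.

[BSTV] A. C. Barreto, A. Sánchez, E. H. Y. Tall, M. Viana, *Hölder regularity of the top Lyapunov exponent for random matrix products with low-dimensional equator*, arXiv:2610.17153.

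[Ba] P. G. Barrientos, *Pointwise Hölder continuity of Lyapunov exponents of random matrix products*, arXiv:2610.12698.

[BM1] P. G. Barrientos, D. Malicet, *Mostly contracting random maps*, preprint.

[BM2] P. G. Barrientos, D. Malicet, *Limit theorems for random matrix products with a simple top Lyapunov exponent*, arXiv:2610.12678.

[Bo] J. Bochi, *Inequalities for numerical invariants of sets of matrices*, Linear Algebra Appl. 368 (2003).

[BV] C. Bocker-Neto, M. Viana, *Continuity of Lyapunov exponents for random two-dimensional matrices*, Ergodic Theory Dynam. Systems 37 (2017).

[CW] A. Carbery, J. Wright, *Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\mathbb R^n$*, Math. Res. Lett. 8 (2001).

[CS] M. J. Colbrook, G. Stepaniants, *Numerical linear algebra, explained: twenty problem resolutions*, arXiv:2611.40370.

[DG] P. Duarte, T. Graxinha, *Hölder continuity of Lyapunov exponents for non-invertible and non-compact random cocycles*, arXiv:2506.04124.

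[DK1] P. Duarte, S. Klein, *Lyapunov Exponents of Linear Cocycles: Continuity via Large Deviations*, Atlantis Press, 2016.

[DK2] P. Duarte, S. Klein, *Large deviations for products of random two dimensional matrices*, Comm. Math. Phys. 375 (2020).

[DKS] P. Duarte, S. Klein, M. Santos, *A random cocycle with non Hölder Lyapunov exponent*, arXiv:1811.02647.

[FK] H. Furstenberg, Y. Kifer, *Random matrix products and measures on projective spaces*, Israel J. Math. 46 (1983).

[GS] M. Goldstein, W. Schlag, *Hölder continuity of the integrated density of states for quasi-periodic Schrödinger equations and averages of shifts of subharmonic functions*, Ann. of Math. 154 (2001).

[GL] Y. Guivarc'h, É. Le Page, *Spectral gap properties for linear random walks and Pareto's asymptotics for affine stochastic recursions*, Ann. Inst. H. Poincaré Probab. Statist. 52 (2016).

[Ki] Y. Kifer, *Perturbations of random matrix products*, Z. Wahrsch. Verw. Gebiete 61 (1982).

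[LP] É. Le Page, *Régularité du plus grand exposant caractéristique des produits de matrices aléatoires indépendantes et applications*, Ann. Inst. H. Poincaré Probab. Statist. 25 (1989).

[LV] Y. Liu, M. Viana, *Regularity of Lyapunov exponents at one-point Lyapunov spectra: the semisimple case*, arXiv:2605.16718.

[RS] G.-C. Rota, G. Strang, *A note on the joint spectral radius*, Indag. Math. 22 (1960).

[TV] E. H. Y. Tall, M. Viana, *Moduli of continuity for the Lyapunov exponents of random GL(2)-cocycles*, Trans. Amer. Math. Soc. 373 (2020).
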